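\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\VolB}{VolB}
\DeclareMathOperator{\Area}{Area}
\newcommand{\R}{\mathcal R}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Local pseudolocality and strong uniqueness]
{Pseudolocality without completeness and strong uniqueness for Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E20; Secondary 58J35}
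\keywords{Ricci flow, pseudolocality, local entropy, strong uniqueness}

\begin{abstract}
We prove pseudolocality, in every dimension, for smooth Ricci flows which need
not be complete or have bounded curvature. It suffices that one geodesic ball
remain relatively compact. As an application, a complete flow with
$|\Rm|\le a(t)^2(1+d)^2$, where $a$ is nonincreasing and integrable and $d$ is
the distance to a point, is the only complete flow from its initial metric,
provided some covering of its ends has a matching injectivity radius bound.
We also show that a complete metric has at most one Ricci flow with
$|\Rm|=O(t^{-\gamma})$ when $\gamma<2$. This exponent is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Hamilton's Ricci flow \cite{H82} is the equation
\[
 \partial_tg=-2\Ric_g .
\]
Pseudolocality says that a region which is almost Euclidean at time zero stays
regular for a definite time, whatever the metric looks like elsewhere. Both the
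assumption on the initial metric and the conclusion are local. In general
dimension, however, the known theorems require the flow to be complete. In this
paper we remove that requirement and apply the result to uniqueness.

Perelman \cite[Section~10]{P} proved pseudolocality on closed manifolds, and
Chau, Tam and Yu \cite{CTY} treated complete flows of bounded curvature. Wang
\cite{WA,WB} showed that it is enough to bound the local entropy of the initial
metric, which unifies Perelman's theorem with that of Tian and Wang \cite{TW}.
Cheng and Zhang \cite{CZ25} replaced bounded curvature by
$\mathcal L$-completeness. Huang and Peng then dispensed with all curvature
assumptions on the flow, first for initial metrics with Ricci curvature and
injectivity radius uniformly bounded below \cite{HP1}, and very recently under
Wang's local hypothesis \cite{HP2}. Their proofs use completeness through a
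global maximum principle and conservation of mass for the conjugate heat equation.

Completeness cannot simply be omitted. In an example of Topping, described in
\cite{Cheng}, a flow on a Euclidean disc develops large curvature at the center
in arbitrarily short time, because the boundary moves in. The natural local
hypothesis is therefore that a ball remain relatively compact. On surfaces,
curvature estimates under such a hypothesis go back to Chen \cite{Chen}, see
also Simon \cite{Simon}. We show that it suffices in every dimension. Below,
$\mu$ and $\nu$ are the local entropies recalled in Section~\ref{sec:entropy}.

\begin{theorem}[Local pseudolocality]\label{thm:main}
Given $n\ge2$ and $\alpha\in(0,1)$, there is $\delta(n,\alpha)>0$ for which the
following holds. Let $g(t)$, $t\in[0,T]$, be a smooth Ricci flow on $M^n$ with
$g(0)=g_0$, not necessarily complete. Suppose that $p\in M$,
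$r\ge\delta^{-1}\sqrt T$ and
\begin{equation}\label{eq:contain}
 B_{g(t)}(p,r)\Subset M\quad\text{for all } t\in[0,T].
\end{equation}
If
\begin{equation}\label{eq:initial}
 \mu\bigl(B_{g_0}(p,\delta^{-1}\sqrt\tau),g_0,\tau\bigr)\ge-\delta
 \quad\text{for all }\tau\in(0,T],
\end{equation}
then for $t\in(0,T]$ and $x\in B_{g(t)}(p,\alpha^{-1}\sqrt t)$ we have
\begin{equation}\label{eq:conclusion}
 \begin{gathered}
 |\Rm|_{g(t)}(x)\le\frac\alpha t,\qquad \inj_{g(t)}(x)\ge\alpha^{-1}\sqrt t,\\
 \VolB_{g(t)}(x,\rho)\ge(1-\alpha)\omega_n\rho^n
 \quad\text{for }0<\rho\le\alpha^{-1}\sqrt t .
 \end{gathered}
\end{equation}
If $\nu(B_{g_0}(p,r),g_0,T)\ge-\delta$, then \eqref{eq:conclusion} holds for all
$x\in B_{g(t)}(p,r/2)$.
\end{theorem}

For complete flows \eqref{eq:contain} is automatic. Thus
Theorem~\ref{thm:main} contains \cite[Theorem~1.1]{HP2}, and with it
\cite[Theorem~1.1]{HP1}. It also gives Perelman's statement in local form.

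\begin{corollary}\label{cor:perelman}
Given $n\ge2$ and $\alpha\in(0,1)$, there is $\eps(n,\alpha)>0$ for which the
following holds. Let a smooth Ricci flow satisfy \eqref{eq:contain} for some
$r>0$. Suppose that $\R_{g_0}\ge-r^{-2}$ on $B_{g_0}(p,r)$, and that
\[
 \Area_{g_0}(\partial D)^n\ge(1-\eps)n^n\omega_n\Vol_{g_0}(D)^{n-1}
\]
for all smooth domains $D\Subset B_{g_0}(p,r)$. Then \eqref{eq:conclusion} holds
on $B_{g(t)}(p,r/2)$ for $0<t\le\min\{T,\eps r^2\}$.
\end{corollary}

We turn to uniqueness. It is known for complete flows with bounded curvature by
Chen and Zhu \cite{CZ06}, with $|\Rm|=O(t^{-\gamma})$, $\gamma<1$, by Kotschwar
\cite{K14,K15}, and with $|\Rm|=O(t^{-1})$ by Lee \cite{Lee}. Strong uniqueness,
in the sense of Chen \cite{Chen}, is uniqueness among all smooth complete flows.
It holds on surfaces \cite{T15}, and for certain three-manifolds of nonnegative
curvature \cite{Chen,Lee}. In \cite{HP1} it is obtained in all dimensions by
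showing that every complete flow from the given metric lies in Lee's class. The
next theorem enlarges that class. Its second part asks for bounds on only one of
the two flows.

\begin{theorem}[Uniqueness]\label{thm:unique}
Let $g(t)$ and $\hat g(t)$, $t\in[0,T]$, be smooth Ricci flows on $M$ with
$g(0)=\hat g(0)$, and let $\hat g$ be complete. Fix $p\in M$ and a nonincreasing
integrable function $a:(0,T]\to(0,\infty)$, and set
\[
 \Lambda(x,t):=a(t)\bigl(1+d_{\hat g(t)}(p,x)\bigr).
\]
Assume that $|\Rm|_{\hat g(t)}\le\Lambda^2$ and that one of the following holds.
\begin{enumerate}
\item[(i)] $|\Rm|_{g(t)}\le\Lambda^2$.
\item[(ii)] The flow $g$ is complete, and there are compact sets
$K\subset K'\subset M$ and a covering $\pi:\widetilde M\to M\setminus K$ with
\[
 \inj_{\pi^*\hat g(t)}(y)\ge\Lambda(\pi(y),t)^{-1}
 \quad\text{whenever }\pi(y)\notin K',\ t>0.
\]
\end{enumerate}
Then $g(t)=\hat g(t)$ for all $t\in[0,T]$.
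\end{theorem}

In (ii) one may take $K=\emptyset$ and $\pi=\mathrm{id}$. For $K\ne\emptyset$ the
lifted flows are incomplete, and this is where the local form of
Theorem~\ref{thm:main} is needed. Part (i) determines the range of exponents for
which uniqueness holds.

\begin{corollary}\label{cor:exponent}
Let $(M,g_0)$ be complete and $0\le\gamma<2$. There is at most one smooth Ricci
flow on $M\times[0,T]$ with $g(0)=g_0$ and $\sup t^\gamma|\Rm|_{g(t)}<\infty$.
Any such flow is complete. For $\gamma=2$, uniqueness fails in every dimension.
\end{corollary}

The counterexample is Topping's contracting cusp \cite{T12}, whose curvature was
estimated by Topping and Yin \cite{TY}. It is incomplete on $M$ for $t>0$.
Part (ii) gives strong uniqueness for metrics which may collapse at infinity.

\begin{corollary}[Strong uniqueness]\label{cor:strong}
Let $(M,g_0)$ be complete and $d:=d_{g_0}(p,\cdot)$. Say that $g_0$ satisfies
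$(\ast)$ if some covering of the complement of a compact set has injectivity
radius at least $c/(1+d)$ wherever $d$ is large, for some $c>0$. In each case
below, every smooth complete Ricci flow from $g_0$ equals $\hat g$ as long as
both exist.
\begin{enumerate}
\item[(a)] $g_0$ has bounded curvature and satisfies $(\ast)$, and $\hat g$ is
its complete flow of bounded curvature \cite{Shi}.
\item[(b)] $g_0$ is Ricci-flat, satisfies $(\ast)$ and $|\Rm|\le C(1+d)^2$, and
$\hat g\equiv g_0$.
\item[(c)] $n=3$, $\Ric_{g_0}$ is bounded below, $\inf_x\VolB_{g_0}(x,1)>0$, and
$\hat g$ is the flow of Simon and Topping \cite{ST21}.
\end{enumerate}
\end{corollary}

Case (a) covers every metric with finitely many hyperbolic cusp ends, whatever
its compact part. Case (b) extends \cite[Corollary~1.3]{HP1}, and case (c) was
proved for $\Ric_{g_0}\ge0$ in \cite{Lee}. We do not know whether $(\ast)$ can be
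omitted in (a). Uniqueness of complete flows from an arbitrary complete metric
in dimensions $n\ge3$ is also not settled here.

\medskip
\noindent\textbf{Strategy of the proof.}
As in \cite{WB,HP1,HP2}, pseudolocality follows by a blow-up argument once the
local entropy is known to be almost monotone. To prove this on an incomplete
flow, we embed a compact region in a closed manifold and solve the conjugate
heat equation there with an absorbing potential, which is very large where the
metric fails to be a Ricci flow. A barrier built from the distance function
shows that very little mass is absorbed.

The difficulty is that this small mass may carry very negative entropy, since
nothing is known about collapsing near the boundary. We therefore estimate the
absorption of $u\log(1+u)$ as well as that of $u$. The resulting error is a small
multiple of the entropy deficit which we are trying to bound, so it can be
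absorbed. This works for a time comparable to the entropy scale. We then choose
a new test function and repeat, and the losses are summable.

For uniqueness we compare curvature tensors instead of fixing a gauge, an idea
due to Kotschwar \cite{K14}. A Schauder estimate shows that $g-\hat g$ decays
exponentially towards the inside of a ball on which it is small. Over a time
$\rho^2$, where $\rho$ is the curvature scale, this ball loses $O(\rho)$ of its
radius. Its boundary thus moves with speed $O(\Lambda)$, too slowly to come in
from infinity. In case (ii), pseudolocality supplies the curvature bound for $g$
at each step. Related iterations on shrinking balls appear in \cite{Ho,ST21}, and
related interior decay estimates in \cite{BK}.

\medskip

Ricci flows are smooth on their stated domains, including the time endpoints.
We write $\R$ for scalar curvature, $\Box:=\partial_t-\Delta_{g(t)}$,
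$\VolB_g(x,\rho):=\Vol_g(B_g(x,\rho))$, and $\omega_n$ for the volume of the
Euclidean unit ball. Unless stated otherwise, $C,C_0,C_1,\dots$ are positive
constants depending only on $n$.

Section~\ref{sec:heat} contains the barrier and the integral estimate for the
conjugate heat equation. Section~\ref{sec:entropy} proves almost monotonicity of
the local entropy, Section~\ref{sec:pseudo} proves pseudolocality, and
Section~\ref{sec:unique} proves the uniqueness results.

\section{Barriers, heat equations and integral inequalities}\label{sec:heat}

\subsection{Distance distortion}

We use the shrinking balls lemma in the following form.

\begin{lemma}[Simon--Topping {\cite[Corollary~3.3]{ST22}}]\label{lem:balls}
Let $g(t)$, $t\in[t_1,t_2]$, be a Ricci flow with $B_{g(t_1)}(p,r)\Subset M$.
Suppose that $|\Rm|_{g(t)}\le Q$ on $B_{g(t_1)}(p,r)\cap B_{g(t)}(p,r)$ for each
$t$. Then
\[
 B_{g(t_2)}\bigl(p,r-C\sqrt Q\,(t_2-t_1)\bigr)\subset B_{g(t_1)}(p,r).
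\]
\end{lemma}

For a continuous function $s$, we say that $\Box s\ge c$ at a point if some
smooth function $\bar s\ge s$, defined near that point and equal to $s$ there,
satisfies $\Box\bar s\ge c$ there. If $s$ is $1$-Lipschitz in space, then
$|\nabla\bar s|\le1$ at the point. The maximum principle applies to such
supersolutions in the usual way.

Consider a Ricci flow on $M\times[0,T]$ such that
\begin{equation}\label{eq:center}
 \begin{aligned}
 &B_{g(t)}(p,1)\Subset M&&\text{for }t\in[0,T],\\
 &|\Rm|_{g(t)}\le t^{-1}\ \text{ on }B_{g(t)}(p,\sqrt t)&&\text{for }t\in(0,T].
 \end{aligned}
\end{equation}

\begin{lemma}\label{lem:distance}
Assume \eqref{eq:center}, and let $d_t:=d_{g(t)}(p,\cdot)$. The function
\[
 s:=\min\{d_t,0.95\}+4n\sqrt t
\]
is continuous and $1$-Lipschitz in space, the set $\{s\le0.9\}$ is compact, and
$\Box s\ge0$ wherever $t>0$ and $\sqrt t<d_t<0.95$.
\end{lemma}

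\begin{proof}
As $t\to t'$, the metrics $g(t)$ converge uniformly to $g(t')$ on the compact
closure of $B_{g(t')}(p,0.99)$. This gives continuity and compactness. By
\cite[Lemma~8.3(a)]{P}, if $\Ric\le(n-1)Q$ on $B_{g(t)}(p,r_0)$, then
$\Box d_t\ge-(n-1)(\frac23Qr_0+r_0^{-1})$ outside that ball. The proof uses only
variations of one minimizing geodesic, and such a geodesic exists when $d_t<1$.
Take $Q=t^{-1}$ and $r_0=\sqrt t$, and note that $\frac53(n-1)<2n$.
\end{proof}

\subsection{A barrier on a closed manifold}\label{sub:setting}

For the rest of this section we work in a rescaled setting. Let $g(t)$ be a
Ricci flow on $M\times[-2,0]$, let $b\ge2$, and let $s$ be a continuous function,
$1$-Lipschitz in space, such that
\begin{equation}\label{eq:setting}
 \{s\le b\}\text{ is compact},\qquad
 \Box s\ge0\ \text{ on }\{0\le s\le b,\ t>-2\}.
\end{equation}

Choose a smooth compact domain in $M$ whose interior contains the projection of
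$\{s\le b\}$. Let $N$ be its double, or let $N=M$ if $M$ is compact. Extend
$g(t)$ from a neighborhood of that projection to a smooth family of metrics on
$N$. Then
\[
 \partial_tg=-2\Ric+E,\qquad \partial_t\,d\mu=-P\,d\mu,\qquad
 P:=\R-\tfrac12\tr E,
\]
where the tensor $E$ vanishes near $\{s\le b\}$.

Fix a smooth nonincreasing function $\zeta$ with $\zeta=1$ on $(-\infty,0]$ and
$\zeta=0$ on $[1,\infty)$. Choose $\sigma\in(0,1)$ so small that
$\sinh^{-2}\sigma>|\R|+|E|$ on $N\times[-2,0]$. Define
\[
 \ell:=b\,\zeta(s/b)+\sigma,\qquad \Phi:=\sinh^{-2}\ell,
\]
with $\ell=\sigma$ outside $\{s\le b\}$. No constant below depends on $\sigma$.
The function $y=\sinh^{-2}\ell$ satisfies $y'=-2y\sqrt{1+y}$ and $y''=4y+6y^2$.
Since $\Phi$ is a nondecreasing function of $s$, \eqref{eq:setting} gives
\begin{equation}\label{eq:Phi}
 \Box\Phi\ge-C_0\Phi(1+\Phi)\quad\text{on }N\times(-2,0].
\end{equation}
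Moreover $|E|\le\Phi$ everywhere, and $\Phi\le8e^{-2b}$ on $\{s\le0\}$.

The next lemma is a form of Chen's local scalar curvature estimate \cite{Chen}.

\begin{lemma}\label{lem:scalar}
We have $\R\ge-C_1(1+\Phi)$ on $N\times[-1,0]$.
\end{lemma}

\begin{proof}
Let $C_1:=n(C_0+1)$ and $z:=C_1(\Phi+(t+2)^{-1})$. Since $(t+2)^{-1}\ge\frac12$,
\eqref{eq:Phi} gives $\Box z\ge-z^2/n$. The function $\R+z$ is positive for $t$
near $-2$, and positive outside $\{s<b\}$ by the choice of $\sigma$. At a first
zero we would therefore have $\Box\R=2|\Ric|^2\ge2z^2/n$, and hence
$0\ge\Box(\R+z)\ge z^2/n>0$. Thus $\R+z>0$.
\end{proof}

\subsection{The conjugate heat equation with absorption}

Let $A:=2C_0+C_1+n$. Approximating $\ell$ uniformly by a smooth function with
spatial gradient at most $C$, we obtain a smooth function $W$ on
$N\times[-1,0]$ with
\begin{equation}\label{eq:W}
 A\Phi\le W\le2A\Phi,\qquad |\nabla W|^2\le CW^2(1+W).
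\end{equation}
By Lemma~\ref{lem:scalar}, $P+W\ge-C_1$. Let $u$ be a smooth positive solution of
\begin{equation}\label{eq:u}
 \partial_tu=-\Delta u+(P+W)u\quad\text{on }N\times[-1,0].
\end{equation}
Then $\frac d{dt}\int_Nu\,d\mu=\int_NWu\,d\mu\ge0$. Set
\[
 \Psi(u):=u\bigl(1+\log(1+u)\bigr),\qquad U:=\Psi(u).
\]

\begin{lemma}\label{lem:absorb}
We have
\[
 \int_NWU\,d\mu_{g(-1)}+\int_{-1}^0\int_NW(1+W)U\,d\mu\,dt
 \le C\int_N\Phi U\,d\mu_{g(0)}.
\]
\end{lemma}

\begin{proof}
The function $\Psi$ is convex, and $0\le u\Psi'-\Psi=u^2/(1+u)\le\Psi$. Hence
\begin{align*}
 \partial_tU+\Delta U-PU
 &=\Psi''|\nabla u|^2+(P+W)(u\Psi'-\Psi)+W\Psi\\
 &\ge(W-C_1)U.
\end{align*}
Let $\psi\ge0$ solve
\[
 \Box\psi+(W-C_1)\psi=W(1+W),\qquad\psi(-1)=W(-1).
\]
Then $\frac d{dt}\int_N\psi U\,d\mu\ge\int_NW(1+W)U\,d\mu$, so it suffices to show
that $\psi(0)\le C\Phi$. Put $C_2:=4A+C_0+C_1+1$ and
$\bar\psi:=C_2e^{C_2(t+1)}\Phi$. By \eqref{eq:Phi} and \eqref{eq:W}, we have
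$\bar\psi\ge2W$ and
\[
 \Box\bar\psi+(W-C_1)\bar\psi\ge(1+W/2)\bar\psi\ge W(1+W).
\]
The maximum principle gives $\psi\le\bar\psi$.
\end{proof}

\section{Perelman's entropy on evolving balls}\label{sec:entropy}

For $\tau>0$ and a compactly supported Lipschitz function $\varphi\ge0$, set
\[
 \E(g,\varphi^2,\tau):=\int\Bigl(4\tau|\nabla\varphi|^2
 +\bigl(\tau\R-\log\varphi^2-\tfrac n2\log(4\pi\tau)-n\bigr)\varphi^2\Bigr)d\mu_g .
\]
When $\int\varphi^2d\mu_g=1$, this is Perelman's functional $\W(g,\varphi,\tau)$.
Following Wang \cite{WA}, let $\mu(\Omega,g,\tau)$ be its infimum over normalized
$\varphi$ with compact support in the open set $\Omega$, and let
$\nu(\Omega,g,\tau):=\inf_{0<\tau'\le\tau}\mu(\Omega,g,\tau')$. Smooth test
functions give the same infimum. Define the deficit
\[
 m(\Omega,g,\tau):=\max\{-\mu(\Omega,g,\tau),0\},
\]
which is finite for $\Omega\Subset M$. If $\varphi$ is supported in $\Omega$ and
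$q:=\int\varphi^2d\mu_g\le1$, then
\begin{equation}\label{eq:LSI}
 \E(g,\varphi^2,\tau)=q\,\W(g,q^{-1/2}\varphi,\tau)-q\log q\ge-m(\Omega,g,\tau).
\end{equation}
The inequality also holds for $q=0$.

For $u=(4\pi\tau)^{-n/2}e^{-f}>0$, we use Perelman's quantities
\[
 \mathcal S:=\Ric+\nabla^2f-\frac g{2\tau},\qquad
 w:=\tau(2\Delta f-|\nabla f|^2+\R)+f-n .
\]

\subsection{One step of the flow}

\begin{lemma}\label{lem:step}
There is $b_0(n)$ with the following property. Assume \eqref{eq:setting} with
$b\ge b_0$. Let $1\le\tau\le b^4$ and $\tau':=(1-b^{-8})\tau+1$. Then
\[
 m\bigl(\{s(\cdot,-1)<b\},g(-1),\tau'\bigr)
 \ge(1-b^{-4})\,m\bigl(\{s(\cdot,0)<0\},g(0),\tau\bigr)-Cb^{-4}.
\]
\end{lemma}

\begin{proof}
Denote the deficits on the left and right by $m'$ and $m$. We may assume $m>0$.
Let $\varphi$ be a smooth normalized test function on $\{s(\cdot,0)<0\}$. On this
set $\R\ge-2C_1$ by Lemma~\ref{lem:scalar}. Put
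\[
 I:=\int\bigl(4|\nabla\varphi|^2+(\R+2C_1)\varphi^2\bigr)d\mu_{g(0)}\ge0 .
\]

\emph{Step 1: the positive part of the logarithm.}
Apply \eqref{eq:LSI} to $\xi:=(\varphi-1)_+$. Since $\tau\ge1$, we obtain
$\int\xi^2\log\xi^2\le\tau I+m$. The set $\{\varphi>1\}$ has volume at most $1$,
so $\int\xi^2\log_+\xi^2\le\tau I+m+1$. As
$\Psi(\varphi^2)\le C(\varphi^2+\xi^2\log_+\xi^2)$, it follows that
\begin{equation}\label{eq:logplus}
 \int\Psi(\varphi^2)\,d\mu_{g(0)}\le C(1+m+\tau I).
\end{equation}
We pay for the term $\tau I$ by lowering the scale to
$\tilde\tau:=(1-b^{-8})\tau$. Indeed,
\begin{equation}\label{eq:lower}
 \W(g(0),\varphi,\tilde\tau)\le\W(g(0),\varphi,\tau)-b^{-8}\tau I+Cb^{-4}.
\end{equation}

\emph{Step 2: evolution of the entropy.}
For $\eps\in(0,1)$, solve \eqref{eq:u} backward from
$u(0)=(1-\eps)\varphi^2+\eps/\Vol_{g(0)}(N)$. Let $\tau_t:=\tilde\tau-t$, so that
$\frac12\le\tau_t\le2b^4$ and $\tau_{-1}=\tau'$. Define $f,\mathcal S,w$ using
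$\tau_t$, and let $\E(t):=\E(g(t),u(t),\tau_t)$. We claim that
\begin{equation}\label{eq:derivative}
 \E'(t)=\int_N\bigl(2\tau_t|\mathcal S|^2-\tau_t\langle E,\mathcal S\rangle
 +W(w-1)\bigr)u\,d\mu .
\end{equation}
The derivative is the sum of three first variations. The Ricci flow with its
conjugate heat equation contributes the first term, by \cite[(3.4)]{P}. The
variation $\delta g=E$ with $u\,d\mu$ held fixed contributes the second, by
\cite[Section~1.1]{P} and $\delta f=\frac12\tr E$. The variation $\delta u=Wu$
contributes the third.

The first two terms in the bracket add up to at least
$-\tau_t|E|^2/8\ge-\tau_tW^2$. For the third, integration by parts gives
\begin{align*}
 \int_NW(2\Delta f-|\nabla f|^2)u\,d\mu
 &=\int_N\bigl(W|\nabla f|^2-2\langle\nabla W,\nabla f\rangle\bigr)u\,d\mu\\
 &\ge-\int_N\frac{|\nabla W|^2}Wu\,d\mu .
\end{align*}
We also have $\R\ge-C(1+W)$ and $f-n-1\ge-\log(1+u)-C\tau_t$. With \eqref{eq:W},
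this yields
\begin{equation}\label{eq:Eprime}
 \E'(t)\ge-Cb^4\int_NW(1+W)U\,d\mu .
\end{equation}

\emph{Step 3: cutting off at time $-1$.}
Let $\vartheta\in[0,\pi/2]$ be a Lipschitz function of $\ell(\cdot,-1)$ with
$\vartheta=\pi/2$ on $\{\ell\le1\}$, $\vartheta=0$ on $\{\ell\ge2\}$ and
$|\nabla\vartheta|\le C$. Set $u_1:=u\cos^2\vartheta$ and $u_2:=u\sin^2\vartheta$.
Omitting $g(-1)$ and $\tau'$ from the notation, we compute
\begin{align*}
 &\E(u_1)+\E(u_2)-\E(u)\\
 &\quad=\int_N\bigl(4\tau'|\nabla\vartheta|^2-\cos^2\vartheta\log\cos^2\vartheta
 -\sin^2\vartheta\log\sin^2\vartheta\bigr)u\,d\mu\\
 &\quad\le Cb^4\int_{\{\ell\le2\}}u\,d\mu .
\end{align*}
Dropping the gradient term in $\E(u_2)$ gives
$\E(u_2)\ge-Cb^4\int_{\{\ell\le2\}}(1+W)U\,d\mu$. On $\{\ell\le2\}$ we have
$W\ge C^{-1}$. Finally, $u_1$ has mass at most $1$ and compact support in
$\{s(\cdot,-1)<b\}$. By \eqref{eq:LSI},
\begin{equation}\label{eq:cut}
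 -m'\le\E(u_1)\le\E(-1)+Cb^4\int_NWU\,d\mu_{g(-1)}.
\end{equation}

\emph{Step 4: conclusion.}
Combine \eqref{eq:Eprime}, \eqref{eq:cut} and Lemma~\ref{lem:absorb}, and let
$\eps\to0$. Since $\Phi\le8e^{-2b}$ on the support of $\varphi$,
\[
 -m'\le\W(g(0),\varphi,\tilde\tau)
 +Cb^4e^{-2b}\int\Psi(\varphi^2)\,d\mu_{g(0)}.
\]
For $b_0$ large, \eqref{eq:logplus} and \eqref{eq:lower} now give
\[
 -m'\le\W(g(0),\varphi,\tau)+b^{-4}m+Cb^{-4}.
\]
Taking the infimum over $\varphi$ proves the lemma.
\end{proof}

\subsection{Almost monotonicity of the local entropy}

\begin{proposition}\label{prop:monotone}
There is $c(n)>0$ such that, if \eqref{eq:center} holds with $T\le c(n)$, then
for $t\in(0,T]$ and $\tau\in(0,\frac12]$,
\[
 (1-t)\,m\bigl(B_{g(t)}(p,\tfrac34),g(t),\tau\bigr)
 \le\sup_{t/3\le\tau'\le t+\tau}m\bigl(B_{g(0)}(p,1),g(0),\tau'\bigr)+Ct .
\]
\end{proposition}

\begin{proof}
Starting from $t_0=t$, $\tau_0=\tau$ and $r_0=0.8$, define
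$\theta_k:=\min\{\tau_k,t_k/2\}$ and
\[
 t_{k+1}:=t_k-\theta_k,\qquad
 \tau_{k+1}:=(1-\theta_k^2)\tau_k+\theta_k,\qquad
 r_{k+1}:=r_k+\theta_k^{1/4}.
\]
Then $\tau_k\le1$ and $\theta_k/2\le\tau_{k+1}-\tau_k\le\theta_k$. As long as
$\theta_k=\tau_k$, the numbers $\tau_k$ grow by a factor of at least $3/2$. Once
$\theta_k=t_k/2$, this remains so and $\theta_k$ halves at each step. Hence
$t_k\to0$, $\sum\theta_k=t$ and $\sum\theta_k^{1/4}\le Ct^{1/4}$. Moreover,
$\tau_k$ increases to a limit in $[\tau+t/2,\tau+t]$. Choose $c(n)$ so that
$r_k\le0.9$, $4n\sqrt T\le0.05$ and $T^{-1/4}\ge b_0$.

Let $s$ be as in Lemma~\ref{lem:distance}, and put
$\Omega_k:=\{s(\cdot,t_k)<r_k\}$ and $m_k:=m(\Omega_k,g(t_k),\tau_k)$. Rescale the
flow on $[t_k-2\theta_k,t_k]$ by $\theta_k^{-1}$. The function
$\theta_k^{-1/2}(s-r_k)$ then satisfies \eqref{eq:setting} with
$b=\theta_k^{-1/4}$, and $1\le\tau_k/\theta_k\le b^4$. Lemma~\ref{lem:step} gives
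\[
 m_{k+1}+C\ge(1-\theta_k)(m_k+C).
\]
Since $\prod(1-\theta_k)\ge1-t$, we obtain $(1-t)m_0\le m_k+Ct$ for all $k$. Note
that $B_{g(t)}(p,\frac34)\subset\Omega_0$.

It remains to let $k\to\infty$. For large $k$ we have
$\Omega_k\subset B_{g(0)}(p,0.95)$, and $g(t_k)\to g(0)$ smoothly on the closure
of this ball. There $J_k:=(d\mu_{g(t_k)}/d\mu_{g(0)})^{1/2}\to1$ in $C^1$.
Consequently there are positive $\eps_k\to0$ such that
\[
 \W(g(t_k),\varphi,\tau_k)\ge\W\bigl(g(0),J_k\varphi,(1-\eps_k)\tau_k\bigr)-\eps_k
\]
for every normalized test function $\varphi$ on $\Omega_k$. For large $k$, the
scale $(1-\eps_k)\tau_k$ lies in $[t/3,t+\tau]$. So $\limsup m_k$ is at most the
supremum in the statement.
\end{proof}

\section{Local pseudolocality}\label{sec:pseudo}

\subsection{Entropy rigidity}

The following fact is well known, see \cite{P,WB}. We include the short argument.

\begin{lemma}\label{lem:rigid}
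Let $g(t)$, $t\in(-c,0]$, be a complete Ricci flow with bounded curvature on a
connected manifold $M$. If $\mu(M,g(t),-t)\ge0$ for all $t\in(-c,0)$, then
$(M,g(0))$ is isometric to $\mathbb R^n$.
\end{lemma}

\begin{proof}
Let $u$ be a conjugate heat kernel based at time $0$, and let $\tau=-t$. Then
$\int u\,d\mu=1$, and Perelman's Harnack inequality $w\le0$ holds
\cite[Section~9]{P}, \cite[Section~7]{CTY}. For a compactly supported cutoff
$0\le\chi\le1$, \eqref{eq:LSI} and integration by parts give
\[
 0\le\E(g(t),\chi^2u,\tau)
 =\int\bigl(\chi^2w+4\tau|\nabla\chi|^2-\chi^2\log\chi^2\bigr)u\,d\mu .
\]
Letting $\chi\to1$ with $\sup|\nabla\chi|\to0$ shows that $w\equiv0$. Since
$(-\partial_t-\Delta+\R)(wu)=-2\tau|\mathcal S|^2u$, we get $\mathcal S\equiv0$.
The vector field $\nabla f$ then has at most linear growth, so the metrics
$g(t)/\tau$ are mutually isometric. Thus $\tau\sup|\Rm|_{g(t)}$ is constant.
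Letting $t\to0$ shows that the flow is flat and static. Finally,
$\nabla^2f=g/(2\tau)$ forces it to be Euclidean.
\end{proof}

\subsection{Pseudolocality from entropy}

\begin{proposition}\label{prop:pseudo}
Given $\alpha\in(0,1)$, there is $\delta_1(n,\alpha)>0$ with the following
property. If \eqref{eq:center} holds with $T\le\delta_1$, and
\[
 \mu\bigl(B_{g(0)}(p,1),g(0),\tau\bigr)\ge-\delta_1
 \quad\text{for all }\tau\in[T/6,T],
\]
then \eqref{eq:conclusion} holds for $t=T$ and all $x\in B_{g(T)}(p,\frac12)$.
\end{proposition}

\begin{proof}
Otherwise there are flows $(M_i,g_i(t),p_i)$ on $[0,T_i]$ satisfying the
hypotheses with $\delta_1=1/i$, and points $x_i\in B_{g_i(T_i)}(p_i,\frac12)$ at
which \eqref{eq:conclusion} fails. Write $d_{i,t}:=d_{g_i(t)}(p_i,\cdot)$.

\emph{Claim.} Let $c>0$, and suppose that $\bar x_i\in M_i$, $\bar t_i\le T_i$ and
$Q_i,\beta_i>0$ satisfy
\[
 d_{i,\bar t_i}(\bar x_i)\le\tfrac34-\beta_i,\qquad
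 \beta_i^2Q_i\to\infty,\qquad \bar t_i-c/Q_i\ge T_i/2 .
\]
Suppose also that $|\Rm|\le32Q_i$ wherever $t\in[\bar t_i-c/Q_i,\bar t_i]$ and
$d_{i,t}\le\frac34-\frac14\beta_i$. Then a subsequence of
$(M_i,Q_ig_i(\bar t_i),\bar x_i)$ converges smoothly to $\mathbb R^n$.

To prove the claim, let $D_i:=B_{g_i(\bar t_i)}(\bar x_i,\beta_i/2)$. By
Lemma~\ref{lem:balls} and $\beta_i^2Q_i\to\infty$, for large $i$ we have
$D_i\subset B_{g_i(t)}(p_i,\frac34-\frac14\beta_i)$ for all $t$ in the given
interval. Hence $|\Rm|\le32Q_i$ on $D_i$ at those times. For such $t<\bar t_i$,
we have $[t/3,\bar t_i]\subset[T_i/6,T_i]$, so Proposition~\ref{prop:monotone}
gives
\[
 m\bigl(D_i,g_i(t),\bar t_i-t\bigr)\le C/i .
\]
Now consider the flows $Q_ig_i(\bar t_i+t/Q_i)$, $t\in[-c,0]$. They have uniformly
bounded curvature on the relatively compact balls $D_i$, whose radii tend to
infinity. Test the entropy bound at time $-c/2$ with a cutoff of the unit ball
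about $\bar x_i$. By volume comparison, this bounds the volume of that ball from
below, and \cite{CGT} then bounds the injectivity radius. By Hamilton's
compactness theorem \cite{H95}, in the local form of \cite[Chapter~5]{MT}, a
subsequence converges to a complete flow $g_\infty(t)$, $t\in(-c,0]$, with bounded
curvature. Transplanting compactly supported test functions gives
$\mu(M_\infty,g_\infty(t),-t)\ge0$. The claim follows from Lemma~\ref{lem:rigid}.

We now use a weighted point-picking as in \cite{WB,HP1}. Let
\[
 q_i:=\max_{M_i\times[T_i/2,T_i]}
 (t-T_i/2)\,|\Rm|_{g_i(t)}\,\bigl(\tfrac34-d_{i,t}\bigr)_+^2 .
\]
Suppose that $q_i\ge q>0$ along a subsequence. Let the maximum be attained at
$(\bar x_i,\bar t_i)$, and put $Q_i:=|\Rm|(\bar x_i,\bar t_i)$ and
$\beta_i:=\frac34-d_{i,\bar t_i}(\bar x_i)$. Then $(\bar t_i-T_i/2)Q_i\ge q$ and
$\beta_i^2Q_i\ge2q/T_i\to\infty$. By maximality, the claim applies with $c=q/2$.
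This is impossible, since the rescaled curvature has norm $1$ at $\bar x_i$.

Hence $q_i\to0$. The claim then applies with $\bar x_i=x_i$, $\bar t_i=T_i$,
$Q_i=1/T_i$ and $\beta_i=c=\frac14$. So a subsequence of
$(M_i,T_i^{-1}g_i(T_i),x_i)$ converges smoothly to $\mathbb R^n$, and
\eqref{eq:conclusion} holds at $x_i$ for some large $i$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\delta:=\min\{\delta_1,\alpha\}/6$. Let $T_1\le T$ be maximal such that
$|\Rm|_{g(t)}\le t^{-1}$ on $B_{g(t)}(p,\sqrt t)$ for all $t\in(0,T_1]$. By
smoothness, $T_1>0$. For $t\le T_1$, put $r_t:=\delta^{-1}\sqrt{t/6}$. By
\eqref{eq:initial}, we have $\mu(B_{g_0}(p,r_t),g_0,\tau)\ge-\delta$ for
$\tau\in[t/6,t]$. Apply Proposition~\ref{prop:pseudo} to the flow on $[0,t]$,
rescaled so that $r_t=1$. This gives \eqref{eq:conclusion} on $B_{g(t)}(p,r_t/2)$,
which contains $B_{g(t)}(p,\alpha^{-1}\sqrt t)$. Since $\alpha<1$, continuity
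forces $T_1=T$. This proves the first assertion.

The hypothesis of the second assertion implies \eqref{eq:initial}, so again
$T_1=T$. Now apply Proposition~\ref{prop:pseudo} with $r$ in place of $r_t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:perelman}]
Suppose that an open set $\Omega$ satisfies the stated isoperimetric inequality
and $\R_g\ge-\lambda$ on $\Omega$. By \cite[Lemma~3.5]{WA} and the Euclidean
logarithmic Sobolev inequality,
\begin{equation}\label{eq:iso}
 \mu(\Omega,g,\tau)\ge\log(1-\eps)-\lambda\tau .
\end{equation}
Hence $\nu(B_{g_0}(p,r),g_0,\eps r^2)\ge\log(1-\eps)-\eps$. For small $\eps$, the
second assertion of Theorem~\ref{thm:main} applies on $[0,\min\{T,\eps r^2\}]$.
\end{proof}

\section{Strong uniqueness}\label{sec:unique}

\subsection{A local stability estimate}

For a complete metric $k$ and a tensor $h$, let $\|h\|_{x,k}$ be the $C^{2,1/2}$
norm of $\exp_x^*h$ on the unit ball of $(T_xM,k)$. Suppose that $|\Rm|_k\le1$ and
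$|\nabla^j\Rm|_k\le C_*$ for $j\le10$ on $B_k(x,5)$. Then, on the ball of radius
$3$, the metric $\exp_x^*k$ is uniformly equivalent to the Euclidean metric and
bounded in $C^8$, see \cite{H95}. The transition maps between such charts are
therefore bounded in $C^4$. No injectivity radius bound is needed for this. It
follows that
\begin{equation}\label{eq:charts}
 \|\exp_x^*h\|_{C^{2,1/2}(B_2)}+\|h\|_{x,k'}
 \le C\sup_{d_k(x,y)\le2}\|h\|_{y,k}
\end{equation}
whenever $k/2\le k'\le2k$ and $k'$ is bounded in $C^6$ with respect to $k$. Here
$C$ depends on $n$, $C_*$ and this last bound.

\begin{lemma}\label{lem:stable}
There is $\eps_0(n)>0$ with the following property. Let $g,\hat g$ be Ricci flows
on $M\times[t_-,t_+]$, where $-1\le t_-\le0<t_+\le1$ and either $t_-=-1$ or
$g(t_-)=\hat g(t_-)$. Suppose that $\hat g(0)$ is complete, and write
\[
 h:=g-\hat g,\qquad d:=d_{\hat g(0)}(p,\cdot),\qquad
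 \|\cdot\|_x:=\|\cdot\|_{x,\hat g(0)}.
\]
Assume that on $\{d\le L\}$ we have $|\Rm|_{\hat g(0)}\le1$, that both flows
satisfy $|\nabla^j\Rm|\le C_*$ there for $j\le10$ at all times, and that
$\|h(t)\|_x\le\eps_0e^{d(x)-L}$ there for $t\le0$. Then
\[
 \|h(t)\|_x\le C(n,C_*)\,e^{d(x)-L}
 \quad\text{for }d(x)\le L-10,\ t\in[t_-,t_+].
\]
\end{lemma}

\begin{proof}
In this proof $C$ may depend on $C_*$. Fix $x$ with $d(x)\le L-10$, and work in
the chart $\exp_x$ on $B_2$. For small $\eps_0$, both metrics are uniformly
positive and bounded in $C^{2,1/2}$ at time $0$. The Christoffel symbols of $g$
satisfy
\[
 \partial_t\Gamma=g^{-1}*\nabla\Ric,\qquad
 \partial_t\partial\Gamma=g^{-1}*(\nabla^2\Ric+\Gamma*\nabla\Ric).
\]
Integrating in time, we bound in turn $g$, $g^{-1}$, $\Gamma$ and
$\partial\Gamma$. The second equation then shows that
$\partial\Gamma(t)-\partial\Gamma(0)$ is uniformly Lipschitz in space. The same
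applies to $\hat g$. Thus $g(t)$, $\hat g(t)$ and $\Ric_{\hat g(t)}$ are bounded
in $C^{2,1/2}(B_2)$ at all times. In particular,
\begin{equation}\label{eq:rough}
 \|h(t)\|_x\le C\quad\text{for }d(x)\le L-10 .
\end{equation}

The Ricci tensor of a Ricci flow satisfies $\partial_t\Ric=\Delta^L_g\Ric$. In
coordinates, the Lichnerowicz Laplacian $\Delta_g^L$ equals
$g^{ij}\partial_i\partial_j$ plus lower order terms, whose coefficients are smooth
functions of $g$, $\partial g$ and $\partial^2g$. Hence
$S:=\Ric_g-\Ric_{\hat g}$ solves
\[
 \partial_tS-\Delta_g^LS=F:=(\Delta^L_g-\Delta^L_{\hat g})\Ric_{\hat g},
\]
and at each time
\[
 \|F\|_{C^{0,1/2}(B_2)}+\|S\|_{C^0(B_2)}\le C\|h\|_{C^{2,1/2}(B_2)}.
\]
If $t_->-1$, then $S$, $F$ and $\partial_tS$ vanish at $t_-$. In that case we
extend $h$, $S$ and $F$ by zero to earlier times, and freeze the coefficients.

We use the interior Schauder estimate for coefficients and data which are
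H\"older continuous in space, uniformly in time \cite{Br,Kn}:
\[
 \|S(t)\|_{C^{2,1/2}(B_1)}\le C\sup_{t-1\le t'\le t}
 \bigl(\|F(t')\|_{C^{0,1/2}(B_2)}+\|S(t')\|_{C^0(B_2)}\bigr).
\]
It applies to our system because the principal part is scalar and the lower
order terms are absorbed by interpolation. Since $\partial_th=-2S$,
\eqref{eq:charts} gives
\begin{equation}\label{eq:delay}
 \|\partial_th(t)\|_x\le C\sup\bigl\{\|h(t')\|_y:\ t'\le t,\
 d_{\hat g(0)}(x,y)\le2\bigr\}
 \quad\text{for }t\ge0 .
\end{equation}

Let $\Xi(t)$ be the supremum of $e^{L-d(x)}\|h(t')\|_x$ over $t'\le t$ and
$d(x)\le L-10$. Points with $d(x)\ge L-12$ contribute at most $C$, by
\eqref{eq:rough}. At the remaining points we integrate \eqref{eq:delay} from time
$0$. This gives $\Xi(t)\le C+C\int_0^t\Xi$, and Gronwall's inequality completes
the proof.
\end{proof}

\subsection{Iteration on shrinking balls}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
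The hypotheses are preserved when $a$ is increased. Replacing $a(t)$ by
$t^{-1/2}+2\int_0^1\lambda\,a(\lambda t)\,d\lambda$, which is again nonincreasing
and integrable, we may assume that
\begin{equation}\label{eq:a}
 a(t)\ge t^{-1/2},\qquad t^2a(t)\text{ is nondecreasing}.
\end{equation}
In case (ii), we enlarge $K'$ to contain the closed unit neighborhood of $K$ with
respect to every $g(t)$. This is possible because $g$ is complete.

\emph{Step 1: times, scales and radii.}
We will choose small $\eps\le\eps_0$ and $\eta$, and then a large $\kappa$, all
depending only on $n$. Let $L_0$ be large, and let $t_*\in(0,T)$ be small
depending on $L_0$. Starting from $t_0=0$, define
\[
 \rho_j:=\frac{\eta}{a(\max\{t_j,t_*\})L_j},\qquad
 t_{j+1}:=\min\{t_j+\rho_j^2,T\},\qquad L_{j+1}:=L_j-\kappa\rho_j ,
\]
and stop when $t_{j+1}=T$. By \eqref{eq:a},
\begin{equation}\label{eq:rho}
 \rho_j\le\eta\max\{t_j,t_*\}^{1/2}/L_j\le\eta\sqrt T/L_j .
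\end{equation}
If $L_j$ is large and $t_{j+1}<T$, then \eqref{eq:a} and \eqref{eq:rho} give
$\rho_j\le\rho_{j+1}\le\frac65\rho_j$ and
\[
 \log\frac{L_j}{L_{j+1}}\le\frac{2\kappa\rho_j}{L_j}
 =\frac{2\kappa}\eta\,a(\max\{t_j,t_*\})\rho_j^2
 \le\frac{4\kappa}\eta\int_{t_j}^{t_{j+1}}a(t)\,dt .
\]
So for large $L_0$, induction shows that
\begin{equation}\label{eq:L}
 L_j\ge c_*L_0,\qquad c_*:=\exp\Bigl(-\frac{4\kappa}\eta\int_0^Ta\Bigr)>0 .
\end{equation}
Since $\rho_j\ge\rho_0$, the process reaches $T$ in finitely many steps. By
\eqref{eq:rho} and \eqref{eq:L}, $\max_j\rho_j\to0$ as $L_0\to\infty$.

Let $d_j:=d_{\hat g(t_j)}(p,\cdot)$ and $D_j:=\{d_j\le L_j\}$, and write
\[
 \|h\|_{x,j}:=\|\rho_j^{-2}(g-\hat g)\|_{x,\rho_j^{-2}\hat g(t_j)} .
\]
We prove by induction that $D_j\subset D_0$ and
\begin{equation}\label{eq:induction}
 \|h(t)\|_{x,j}\le\eps\,e^{(d_j(x)-L_j)/\rho_j}
 \quad\text{for }x\in D_j,\ t\in[t_j-2\rho_j^2,t_j]\cap[0,T].
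\end{equation}
This is trivial for $j=0$. Assume it for some $j$. Rescale both flows by
$\rho_j^{-2}$ and translate $t_j$ to $0$, so that $t_{j+1}$ becomes some
$t_+\le1$. Put $d:=d_j/\rho_j$ and $L:=L_j/\rho_j$. Steps 2 and 3 are written in
these rescaled variables.

\emph{Step 2: curvature bounds.}
Suppose first that $t_j<t_*$. Both flows are smooth on the compact set
$D_0\times[0,T]$, and $\rho_j\le\sqrt{t_*}$. If $t_*$ is small, both rescaled flows
thus satisfy $|\nabla^i\Rm|\le\eta^2$ for $i\le10$ on $D_j$ at all times.

Suppose now that $t_j\ge t_*$. By \eqref{eq:rho}, the rescaled interval $[-3,t_+]$
corresponds to original times at least $t_j/2$, at which $a\le4a(t_j)$. Hence
$\rho_j\Lambda\le12\eta$ wherever the rescaled $\hat g(t)$-distance from $p$ is at
most $2L$. As long as this distance bound holds on $D_j$, lengths of curves in
$D_j$ change by a factor of at most $e^{C\eta^2}<2$. By continuity, it therefore
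holds throughout $[-3,t_+]$, and
\begin{equation}\label{eq:hatbound}
 \rho_j\Lambda\le12\eta,\qquad|\Rm|_{\hat g}\le144\eta^2
 \quad\text{on }D_j\times[-3,t_+].
\end{equation}
By Shi's local estimates \cite{Shi}, the derivatives of $\Rm_{\hat g}$ are bounded
by dimensional constants on $\{d\le L-2\}\times[-2,t_+]$. We claim that
\begin{equation}\label{eq:gbound}
 |\Rm|_g\le1\quad\text{on }\{d\le L-\eta^{-1}\}\times[-\tfrac32,t_+].
\end{equation}
In case (i) this follows from \eqref{eq:hatbound}. In case (ii) it holds on the
compact set $K'$ when $L_0$ is large, because $\rho_j$ is then small. So let
$x\notin K'$ with $d(x)\le L-\eta^{-1}$, and choose $y\in\pi^{-1}(x)$.

Let $\delta=\delta(n,\frac12)$ be given by Theorem~\ref{thm:main}, and let
$r:=\sqrt3/\delta$. The injectivity radius of $\pi^*\hat g(-2)$ at $y$ is at least
$1/(12\eta)$, which exceeds $2r$ for small $\eta$. Consider normal coordinates for
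this metric on the ball of radius $2r$ about $y$. By \eqref{eq:induction} and
\eqref{eq:hatbound}, as $\eps,\eta\to0$ the metric $\pi^*g(-2)$ becomes uniformly
close to the Euclidean metric in these coordinates, and its scalar curvature
becomes uniformly small. By \eqref{eq:iso}, we can thus fix $\eps$ and $\eta$ so
that
\[
 \nu\bigl(B_{\pi^*g(-2)}(y,r),\pi^*g(-2),3\bigr)\ge-\delta .
\]
For large $L_0$ we have $r\rho_j<1$. Since $g$ is complete and $x\notin K'$, each
ball $B_{\pi^*g(t)}(y,r)$ is then relatively compact in $\widetilde M$.
Theorem~\ref{thm:main}, applied to $\pi^*g$ from time $-2$, gives
$|\Rm|_{g(t)}(x)\le\frac1{2(t+2)}$. This proves \eqref{eq:gbound}.

By \eqref{eq:induction}, $g(-\frac32)$ and $\hat g(0)$ are uniformly equivalent on
$D_j$. Shi's estimates now bound the derivatives of $\Rm_g$ by dimensional
constants on $\{d\le L-2\eta^{-1}\}\times[-1,t_+]$.

\emph{Step 3: propagation of the decay.}
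In both cases of Step 2, Lemma~\ref{lem:stable} applies with $L-2\eta^{-1}$ in
place of $L$ and with $t_-=\max\{-1,-t_j/\rho_j^2\}$. Together with
\eqref{eq:induction}, it gives
\begin{equation}\label{eq:decay}
 \|h(t)\|_{x,j}\le C_3e^{d(x)-L}\quad\text{for }d(x)\le L-3\eta^{-1}
\end{equation}
at all times $t\in[-2,t_+]$ at which the flows are defined. The constant $C_3$
depends only on $n$, and not on $\kappa$.

\emph{Step 4: the next scale.}
Return to the original variables, and suppose that $t_{j+1}<T$. For small $\eta$,
Lemma~\ref{lem:balls} and Step 2 give $d_j\le d_{j+1}+\rho_j$ on $D_{j+1}$. In
particular $D_{j+1}\subset D_j$. Since $\rho_{j+1}\le\frac65\rho_j$,
\[
 [t_{j+1}-2\rho_{j+1}^2,t_{j+1}]\subset[t_j-2\rho_j^2,t_{j+1}].
\]
The bounds of Step 2 allow us to use \eqref{eq:charts} with
$k=\rho_j^{-2}\hat g(t_j)$ and $k'=\rho_{j+1}^{-2}\hat g(t_{j+1})$. If
$\kappa\ge4\eta^{-1}$ and $x\in D_{j+1}$, then \eqref{eq:decay} yields
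\[
 \|h(t)\|_{x,j+1}\le C_4e^{(d_{j+1}(x)-L_j)/\rho_j}
 \le C_4e^{-\kappa}e^{(d_{j+1}(x)-L_{j+1})/\rho_{j+1}} .
\]
In the last inequality we used $d_{j+1}(x)\le L_{j+1}$ and $\rho_j\le\rho_{j+1}$.
Choosing $\kappa$ so that $C_4e^{-\kappa}\le\eps$ closes the induction.

Finally, fix $(x,t)\in M\times[0,T]$ and choose $j$ with $t\in[t_j,t_{j+1}]$. The
distances $d_j(x)$ are bounded independently of $j$ and $L_0$. For large $L_0$,
\eqref{eq:decay} and \eqref{eq:L} give
\[
 |g(t)-\hat g(t)|_{\hat g(t_j)}(x)\le Ce^{-c_*L_0/2}.
\]
Letting $L_0\to\infty$ proves that $g(t)=\hat g(t)$ at $x$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:exponent}]
Suppose that $|\Rm|_{g(t)}\le C_*t^{-\gamma}$ with $\gamma<2$. Given $r$,
smoothness gives $B_{g(t')}(p,r-1)\subset B_{g_0}(p,r)$ for all small $t'$. Apply
Lemma~\ref{lem:balls} on the dyadic intervals $[2^{-k-1}t,2^{-k}t]$. The losses in
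radius are summable because $\gamma<2$. Hence
$B_{g(t)}(p,r-C')\subset B_{g_0}(p,r)$ with $C'$ independent of $r$, and $g(t)$ is
complete. Uniqueness follows from Theorem~\ref{thm:unique}(i), with $a$ a multiple
of $t^{-\gamma/2}$.

For $\gamma=2$, let $g_0$ be the complete hyperbolic metric on the punctured disc.
One flow from $g_0$ is $(1+2t)g_0$. By \cite[Theorems~1.1 and~1.2]{TY}, there is
also a complete Ricci flow on the whole disc for $t>0$, which attains $g_0$
locally smoothly away from the origin and has Gauss curvature at most $Ct^{-2}$
for small $t$. Its scalar curvature is at least $-1/t$ by
\cite[Corollary~2.3]{Chen}. Its restriction to the punctured disc is thus a second
flow from $g_0$ with $|\Rm|=O(t^{-2})$. Products with $\mathbb R^{n-2}$ give
examples in all dimensions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:strong}]
We check the hypotheses of Theorem~\ref{thm:unique}(ii) on a compact time
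interval. In case (b), take $a$ to be a large constant.

In case (a), the metrics $\hat g(t)$ have bounded curvature and are uniformly
equivalent to $g_0$. Far out in the covering, the balls of radius $\rho=c/(1+d)$
therefore have volume at least $c'\rho^n$ at all times. By \cite{CGT}, the
injectivity radius there is at least $c''/(1+d)$. Again a large constant $a$ works.

In case (c), the flow of \cite{ST21} is complete and satisfies
$|\Rm|\le C_*/t$, $\Ric\ge-C_*$ and $\VolB_{\hat g(t)}(x,1)\ge C_*^{-1}$ for some
$C_*$. Volume comparison and \cite{CGT} give $\inj_{\hat g(t)}\ge c\sqrt t$. Take
$K=\emptyset$, $\pi=\mathrm{id}$, and $a$ a large multiple of $t^{-1/2}$.
\end{proof}

\end{document}
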